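\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\e}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\pp}{\mathfrak p}
\newcommand{\nn}{\mathsf n}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Junctions of domain walls]{Junctions of domain walls in semilinear wave equations}
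\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that domain walls in a vector-valued wave equation with a multi-well potential move as timelike minimal networks. Given such a network, in any dimension and with triple or higher junctions, every family of solutions whose initial phases, energy and momentum converge to those of the network converges to it for as long as it remains smooth. The potential needs no symmetry or nondegeneracy. We impose a stability condition on the surface tensions, which for three wells follows from the strict triangle inequalities.
\end{abstract}
\maketitle

\section{Introduction}

In 1990 Neu \cite{Neu} argued that a thin kink in a semilinear wave equation sweeps out a timelike minimal hypersurface. If the potential has three or more wells, then walls of different types can meet. One expects each wall to remain minimal, and the tensions to balance in the rest frame of each junction. In this paper we prove that this is what happens, for general potentials and in every dimension.

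Wall junctions occur in supersymmetric field theories \cite{GT,CHT}. They also occur in cosmology, where networks with junctions have been simulated extensively, see for example \cite{AMMMO}. In two space dimensions the expected equations of motion are those of relativistic strings joined at Y-junctions, studied by Copeland, Kibble and Steer \cite{CKS}. A varifold formulation that allows junctions was proposed in \cite{BNO2}.

The corresponding elliptic and parabolic problems have a large literature. Baldo \cite{Baldo} identified the $\Gamma$-limit of the static energy. Entire solutions with a triple junction were constructed in \cite{BGS} for symmetric potentials, and only recently without symmetry \cite{SS,AG}. For the vectorial Allen--Cahn equation, the limiting network flow was derived formally in \cite{BR}. Convergence was proved in \cite{LS} assuming convergence of the time-integrated energies, and in \cite{FM} for a special class of potentials.

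For wave equations, the rigorous results that we know of concern defects without junctions. Bellettini, Novaga and Orlandi \cite{BNO1} obtained a minimal limit under assumptions on the limiting energy. Jerrard \cite{J} proved that a smooth wall for a scalar double-well potential follows a timelike minimal hypersurface, and sharper descriptions were given in \cite{EJ,dPJM}. Czubak and Jerrard \cite{CJ} treated a smooth vortex string in the abelian Higgs model. To our knowledge, the motion of a junction has not been derived from a wave equation for any potential or in any dimension.

Our starting point is the scheme of \cite{CJ}, which originates in \cite{J}. There one follows two quantities: a weighted energy, measured in excess of the sharp lower bound for a cross-section of the defect, and a functional that records how well the topological charge is confined near the expected surface. Their rates of change are bounded by the excess, so Gronwall's inequality applies. Two things stand in the way at a junction. The estimates are carried out in normal coordinates, which do not exist there. They also use a lower bound for cross-sections at fixed $\e$, whose analog near a junction is delicate for a general potential.

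We deal with the second difficulty by passing to the limit first. We show that the limiting stress-energy tensor is always the Nambu--Goto tensor of the limiting interfaces, plus a remainder that satisfies the dominant energy condition. We deal with the first by combining the weighted energy and the confinement functional into one future-directed current, defined without coordinates. The confinement functional is built from a Lorentzian version of the paired calibrations of Lawlor and Morgan \cite{LM}. The use of a moving calibration to prove weak-strong uniqueness is due to Jerrard and Smets \cite{JS} for the binormal flow. For multiphase mean curvature flow it is due to Fischer, Hensel, Laux and Simon \cite{FHLS} in the plane, and to Hensel and Laux \cite{HL} for double bubbles. The construction given here differs from theirs and covers junctions of every order.

We now describe the model and the networks, and then state the result.

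\subsection{The multi-well model}

Let $n\ge2$. We consider
\begin{equation}\label{nlw}
\partial_t^2u-\Delta u+\e^{-2}W'(u)=0,\qquad u:[0,\infty)\times\R^n\to\R^m,\qquad 0<\e\ll1 .
\end{equation}
The potential $W\in C^2(\R^m)$ is nonnegative, vanishes exactly at the points $a_1,\dots,a_K$, and satisfies $W(u)\ge c|u|^2$ for large $|u|$. With $\eta=\operatorname{diag}(-1,1,\dots,1)$, the stress-energy tensor of a solution $u_\e$ is
\[
(T_\e)_{\al\bt}=\e\,\partial_\al u_\e\cdot\partial_\bt u_\e-\eta_{\al\bt}\Big(\frac\e2\,\partial^\mu u_\e\cdot\partial_\mu u_\e+\frac1\e W(u_\e)\Big).
\]
In particular the energy density is
\[
T_\e^{00}=\frac\e2\big(|\partial_tu_\e|^2+|\nabla_xu_\e|^2\big)+\frac1\e W(u_\e).
\]
The surface tensions are $\sigma_{ij}:=d_W(a_i,a_j)$, where
\[
d_W(a,b):=\inf\Big\{\int_0^1\sqrt{2W(q)}\,|q'|\,ds\ :\ q\text{ Lipschitz},\ q(0)=a,\ q(1)=b\Big\}.
\]
They are positive for $i\ne j$.

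\subsection{Timelike minimal networks}

Let $\Omega_1,\dots,\Omega_K$ be disjoint open subsets of an open set $O\subset\R^{1+n}$. We call them a \emph{regular network} if for every $p\in O$ there are a neighborhood $U$, a nonempty set $I\subset\{1,\dots,K\}$ and smooth functions $(w_i)_{i\in I}$ vanishing at $p$, such that
\begin{equation}\label{chart}
\Omega_i\cap U=\{w_i>w_j\text{ for all }j\in I\setminus\{i\}\}\quad\text{for }i\in I,
\qquad \Omega_i\cap U=\emptyset\quad\text{for }i\notin I.
\end{equation}
We require that for a fixed $i_0\in I$ the differentials $d(w_i-w_{i_0})$, $i\in I\setminus\{i_0\}$, are linearly independent at $p$, and that their common kernel contains a timelike vector.

Thus $|I|=2$ describes a wall, $|I|=3$ a triple junction, and $|I|=4$ a tetrahedral vertex. Any three smooth sheets with a common timelike boundary, separating three phases and meeting at angles less than $\pi$, are of the form \eqref{chart}. Indeed, one defining function is a combination of the other two with nonvanishing smooth coefficients, so they can be rescaled to have sum zero.

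We write $\Gamma_{ij}:=\overline{\Omega}_i\cap\overline{\Omega}_j\cap O$. This is a timelike hypersurface with corners. Let $\bar N_{ij}$ be its Minkowski unit normal pointing into $\Omega_i$. The network is \emph{minimal} if every $\Gamma_{ij}$ has vanishing Minkowski mean curvature and
\begin{equation}\label{young}
\sigma_{ij}\bar N_{ij}+\sigma_{jk}\bar N_{jk}+\sigma_{ki}\bar N_{ki}=0\qquad\text{on }\Gamma_{ij}\cap\Gamma_{ik},\quad i,j,k\text{ distinct}.
\end{equation}
These are the Euler--Lagrange equations of the action $\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}dA$, where $dA$ is Minkowski area.

To a network we associate the map $\bar u:=\sum_ia_i1_{\Omega_i}$ and the tensor
\[
\bar T:=\sum_{i<j}\sigma_{ij}(\bar N_{ij}\otimes\bar N_{ij}-\eta)\,dA\res\Gamma_{ij}.
\]
Let $v$ be the normal velocity vector of the time slice $\Gamma_{ij}(t)$, and let $\gamma=(1-|v|^2)^{-1/2}$. Then $dA=\gamma^{-1}d\cH^{n-1}dt$, and $\bar T^{0\al}=\bar\pp^\al(t)\,dt$ with
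\[
\bar\pp(t):=\sum_{i<j}\sigma_{ij}\,\gamma\,(1,v)\,\cH^{n-1}\res\Gamma_{ij}(t).
\]

\subsection{The surface tensions}

When $K\ge4$, a junction can be energetically unstable to the insertion of a phase that is absent from it. We exclude this by the following form of the condition in \cite{LM}.

\medskip
\noindent{\bf (H)}\quad \emph{For every set $I$ that occurs in \eqref{chart}, there are points $x_1,\dots,x_K$ in a Euclidean space such that, for $k\ne l$,}
\[
|x_k-x_l|=\sigma_{kl}\ \text{ if }k,l\in I,\qquad |x_k-x_l|<\sigma_{kl}\ \text{ otherwise}.
\]

Condition (H) holds for every network if the $\sigma_{ij}$ are the edge lengths of a nondegenerate simplex. To see this, project the simplex orthogonally onto the affine hull of the face $I$. This covers all two-well potentials, all three-well potentials with strict triangle inequalities, and all potentials whose tensions are equal. For $K=3$ the strict triangle inequalities are forced by \eqref{young} as soon as the network has a junction.

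\subsection{Main theorem}

The result is local. For $0<T_*\le R$ we set
\[
\cC:=\{(t,x):0\le t<T_*,\ |x|<R-t\},\qquad \cC_t:=\{x:|x|<R-t\}.
\]
Weak convergence of measures is always tested against compactly supported continuous functions.

\begin{thm}\label{main}
Let $(\Omega_i)$ be a minimal network in a neighborhood of $\overline\cC$ that satisfies {\rm(H)}. Let $u_\e$ be solutions of \eqref{nlw} such that, as $\e\to0$,
\begin{equation}\label{prepared}
u_\e(0)\to\bar u(0)\ \text{ in }L^1_{loc}(\cC_0),\qquad T_\e^{0\al}(0)\wto\bar\pp^\al(0)\ \text{ in }\cC_0,\quad\al=0,\dots,n .
\end{equation}
Then $T_\e\wto\bar T$ in $\cC$, and for every $t\in[0,T_*)$,
\begin{equation}\label{conclusion}
u_\e(t)\to\bar u(t)\ \text{ in }L^2_{loc}(\cC_t),\qquad T_\e^{0\al}(t)\wto\bar\pp^\al(t)\ \text{ in }\cC_t .
\end{equation}
Moreover, initial data satisfying \eqref{prepared} exist for every such network.
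\end{thm}

\begin{rem}
In particular, the energy at time $t$ tends to zero on compact subsets of $\cC_t$ away from the walls, and the junctions carry no energy of their own. Since any cone may be used, a singularity of the network can affect the conclusion only in its causal future.
\end{rem}

\begin{rem}
The wells may be degenerate. We do not need minimizing connections between them to exist or be unique, and we use no information about entire junction solutions. On the other hand, we obtain no rate of convergence, unlike the results of \cite{J,EJ,dPJM} for a single wall. We also do not treat changes of topology, or networks that fail to be smooth up to their junctions.
\end{rem}

\begin{rem}
Moving junctions are plentiful. For $n=2$, let $c(\tau)$ be any smooth timelike curve parametrized by proper time. Let $e_1,e_2,e_3$ be smooth unit vector fields normal to $c$ with $\sigma_{23}e_1+\sigma_{31}e_2+\sigma_{12}e_3=0$, the tensions satisfying the strict triangle inequalities. For small $s\ge0$, the three surfaces
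\[
(\tau,s)\mapsto\frac12\big(c(\tau+s)+c(\tau-s)\big)+\frac12\int_{\tau-s}^{\tau+s}e_k(\theta)\,d\theta
\]
form a minimal network with junction $c$. For $n\ge3$, the Cauchy--Kovalevskaya theorem gives a local network from any analytic timelike submanifold of codimension two with analytic balanced conormals.
\end{rem}

\begin{rem}
Two of the intermediate results are more general than Theorem \ref{main}. Proposition \ref{limit} describes the limit of \emph{any} family of solutions with locally bounded energy, for all times. Proposition \ref{stab} estimates the deviation of such a limit from a smooth minimal network in terms of the initial data.
\end{rem}

\subsection{Well-posedness}

By a solution of \eqref{nlw} we mean a distributional solution
\[
u_\e\in C([0,\infty);H^1_{loc})\cap C^1([0,\infty);L^2_{loc}),\qquad W(u_\e)\in C([0,\infty);L^1_{loc}),
\]
that conserves energy and momentum locally. That is,
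\begin{equation}\label{cons}
\int_{t>0}T_\e^{\al\bt}\partial_\al Y_\bt\,dx\,dt+\int_{t=0}T_\e^{0\bt}Y_\bt\,dx=0
\qquad\text{for all }Y\in C^1_c([0,\infty)\times\R^n).
\end{equation}
Suppose that $|W''(u)|\le C(1+|u|^r)$ with $r(n-2)\le2$. Then the nonlinearity is locally Lipschitz from $H^1_{loc}$ to $L^2_{loc}$, and the standard energy method gives a unique global solution for all data in $H^1_{loc}\times L^2_{loc}$, see for example \cite{ShS}. This includes all polynomial potentials for $n=2$ and quartic ones for $n=3$. The proofs below use \eqref{cons} and no upper bound on $W$.

\subsection{Some notation}

Greek indices run from $0$ to $n$ and are raised and lowered with $\eta$. Latin indices label the wells. We write $\ip{\cdot,\cdot}$ for the Minkowski product, $|\cdot|$ for the Euclidean norm, and $Y^\flat=\ip{Y,\cdot}$. The gradient $\nabla g$ and the trace $\tr$ are taken with respect to $\eta$. Derivatives along a vector $Y$ are written $Yg$ and $\nabla_YZ$, and $\cL_Y$ is the Lie derivative.

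A \emph{causal cutoff} is a smooth function $\vartheta$ with compact support in $\cC$ (the base included) such that
\[
0\le\vartheta\le1,\qquad\partial_t\vartheta+|\nabla_x\vartheta|\le0 .
\]
Every compact subset of $\cC$ has a causal cutoff equal to $1$ on it. One can take the product of a nonincreasing function of $t$ and a nonincreasing function of $t+\sqrt{|x|^2+\kappa^2}$, with $\kappa$ small.

\subsection{Organization of this paper}

Section \ref{S:limit} identifies the structure of the limiting stress-energy tensor. Section \ref{S:conf} constructs the confinement functional, and is purely geometric. The two are combined in the weighted energy estimate of Section \ref{S:energy}. Theorem \ref{main} is proved in Section \ref{S:proof}.

\section{Energy and interfaces}\label{S:limit}

A symmetric tensor $S$ satisfies the \emph{dominant energy condition} (DEC) if $S(Y,Z)\ge0$ for all future-directed causal vectors $Y,Z$. Such tensors form a convex cone. For them $|S_{\al\bt}|\le S_{00}$, and $-S^{\al\bt}Y_\bt$ is future-directed causal or zero. The basic example is
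\begin{equation}\label{SAV}
S[A,V]:=A-\Big(\frac12\tr A+V\Big)\eta,\qquad A\text{ positive semidefinite},\quad V\ge0 .
\end{equation}
This satisfies the DEC, because it is a sum of stress-energy tensors of scalar fields; see \cite[Section 4.3]{HE}. Note that $S[A,V]_{00}=\frac12\sum_\al A_{\al\al}+V$. A tensor-valued measure satisfies the DEC if its density with respect to its total variation does.

We recall some facts from \cite[Theorems 3.59 and 4.17]{AFP}. Let $E=(E_1,\dots,E_K)$ be a partition of an open subset of $\R^{1+n}$ into sets of locally finite perimeter, and let $\chi_i=1_{E_i}$. The interfaces $S_{ij}=\partial^*E_i\cap\partial^*E_j$, $i<j$, are $n$-rectifiable and disjoint up to $\cH^n$-null sets, and
\[
D\chi_i=\sum_{j\ne i}\nn_{ij}\,\cH^n\res S_{ij},
\]
where $\nn_{ij}=-\nn_{ji}$ is a covector of Euclidean length one. If $\ip{\nn_{ij},\nn_{ij}}>0$ almost everywhere, we say that the interfaces are timelike. In that case we define the unit normal $N_{ij}$ and the area $dA$ by
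\[
dA=\ip{\nn_{ij},\nn_{ij}}^{1/2}d\cH^n,\qquad N_{ij}^\flat\,dA=\nn_{ij}\,d\cH^n,
\]
and we set
\[
T_E:=\sum_{i<j}\sigma_{ij}(N_{ij}\otimes N_{ij}-\eta)\,dA\res S_{ij}.
\]

\begin{defn}
A \emph{generalized flow} in $\cC$ with initial data $(\chi^0,\pp)$ is a pair $(E,T)$ with the following properties.
\begin{enumerate}
\item $E$ is a partition of $\cC\cap\{t>0\}$ with timelike interfaces. Their measure is finite on compact subsets of $\cC$, and $\chi_i$ has trace $\chi_i^0\in BV_{loc}(\cC_0)$ at $t=0$.
\item $T$ and $T_E$ are symmetric tensor-valued Radon measures on $\cC$ that vanish on $\{t=0\}$, and $T':=T-T_E$ satisfies the DEC.
\item $\pp$ is a vector-valued Radon measure on $\cC_0$, and
\begin{equation}\label{conslim}
\int\partial_\al Y_\bt\,dT^{\al\bt}+\int_{\cC_0}Y_\bt\,d\pp^\bt=0\qquad\text{for all }Y\in C_c^1(\cC).
\end{equation}
\end{enumerate}
\end{defn}

Our goal in this section is the following.

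\begin{prop}\label{limit}
Let $u_\e$ be solutions of \eqref{nlw} such that $T_\e^{00}(0)$ is bounded in $L^1_{loc}(\cC_0)$. Then there is a generalized flow $(E,T)$ with data $(\chi^0,\pp)$ such that, along a subsequence,
\[
T_\e\wto T,\qquad T^{0\al}_\e(0)\wto\pp^\al,\qquad u_\e(t)\to\sum_ia_i\chi_i(t)\ \text{ in }L^2_{loc}(\cC_t)\text{ for every }t .
\]
Here $t\mapsto\chi_i(t)$ is continuous in $L^1_{loc}$ and $\chi_i(0)=\chi_i^0$.
\end{prop}

No equipartition of energy is assumed. Its role is played by the vanishing of the normal stress, through the following lemma.

\begin{lem}\label{algebra}
Let $S=S[A,V]$ as in \eqref{SAV}, let $\sigma>0$, and let $\nn$ be a nonzero covector. Assume that
\begin{equation}\label{alg.hyp}
\frac12A(Z,Z)+V\ge\sigma|\nn(Z)|\ \text{ for all vectors }Z,\qquad S^{\al\bt}\nn_\bt=0 .
\end{equation}
Then $\ip{\nn,\nn}>0$. If $\sigma':=\sigma\ip{\nn,\nn}^{1/2}$ and $N^\flat:=\nn/\ip{\nn,\nn}^{1/2}$, then $S-\sigma'(N^\flat\otimes N^\flat-\eta)$ satisfies the DEC.
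\end{lem}

\begin{proof}
Taking $Z$ small with $\nn(Z)\neq0$, we see that $V>0$. Suppose that the vector $Y$ dual to $\nn$ is causal. After a change of sign it is future-directed. Since $S=S[A,0]-V\eta$, we then have $S(Y,\partial_t)\ge VY^0>0$, which contradicts \eqref{alg.hyp}. Hence $\ip{\nn,\nn}>0$.

Let $\ell:=\frac12\tr A+V$ and $\eta_\tau:=\eta-N^\flat\otimes N^\flat$. The second condition in \eqref{alg.hyp} says that $A(N,\cdot)=\ell N^\flat$. Thus
\[
A=\ell\,N^\flat\otimes N^\flat+A_\tau,\qquad S=A_\tau-\ell\,\eta_\tau,
\]
where $A_\tau$ is positive semidefinite and $A_\tau(N,\cdot)=0$. Taking the trace of $A$, we find that $\ell=\frac12\tr A_\tau+(\frac\ell2+V)$. Therefore
\[
S+\sigma'\eta_\tau=A_\tau-\Big(\frac12\tr A_\tau+V_\tau\Big)\eta_\tau,\qquad V_\tau:=\frac\ell2+V-\sigma'.
\]
The first condition in \eqref{alg.hyp}, with $Z=N$, gives $V_\tau\ge0$. So $S+\sigma'\eta_\tau$ has the form \eqref{SAV} on the Lorentzian hyperplane $N^\perp$, and it annihilates $N$. The orthogonal projection onto $N^\perp$ preserves the future causal cone, and the lemma follows.
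\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
{\bf 1.} By \eqref{cons} and the DEC, $\int\vartheta T_\e^{00}(t)\,dx$ is nonincreasing for every causal cutoff $\vartheta$. So the energy on time slices is bounded, uniformly on compact subsets of $\cC$. Along a subsequence,
\[
\e\,\partial_\al u_\e\cdot\partial_\bt u_\e\wto A_{\al\bt},\qquad\e^{-1}W(u_\e)\wto V,\qquad T^{0\al}_\e(0)\wto\pp^\al .
\]
The measures $A$ and $V$ are positive semidefinite and nonnegative respectively, and they vanish on $\{t=0\}$. We have $T_\e\wto T:=S[A,V]$, and \eqref{conslim} follows from \eqref{cons}.

{\bf 2.} This step follows Baldo \cite{Baldo}. Let
\[
\varphi_i:=\min\{d_W(\cdot,a_i),\ \max_{k,l}\sigma_{kl}\}.
\]
This function is Lipschitz, $\varphi_i(a_j)=\sigma_{ij}$, and for every constant vector $Z$,
\begin{equation}\label{MM}
|Z\varphi_i(u_\e)|\le\sqrt{2W(u_\e)}\,|Zu_\e|\le\frac\e2|Zu_\e|^2+\frac1\e W(u_\e)\quad\text{a.e.}
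\end{equation}
Hence $\varphi_i(u_\e(t))$ is bounded in $BV_{loc}(\cC_t)$ and is uniformly Lipschitz in $t$ with values in $L^1_{loc}$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $L^1_{loc}(\cC_t)$ for every $t$.

We also know that $W(u_\e(t))\to0$ in $L^1_{loc}$, and the functions $\varphi_i$ distinguish the wells. So $u_\e(t)$ converges locally in measure to a map $u(t)=\sum_ia_i\chi_i(t)$. The convergence holds in $L^2_{loc}$ because $|u|^2\le C(1+W(u))$. Since
\[
\chi_i=\Big(1-\frac{\varphi_i(u)}{\min_{k\ne l}\sigma_{kl}}\Big)_+,
\]
the functions $\chi_i$ inherit the $BV$ bounds and the continuity in time.

Passing to the limit in \eqref{MM} gives $|D_Z\varphi_i(u)|\le\frac12A(Z,Z)+V$ as measures. On $S_{ij}$ the left-hand side is $\sigma_{ij}|\nn_{ij}(Z)|\cH^n$. Let $\mu:=\cH^n\res\bigcup S_{ij}$, and write
\[
A=A_*\mu+A^s,\qquad V=V_*\mu+V^s,
\]
with $A^s,V^s$ singular with respect to $\mu$. Using a countable dense set of vectors $Z$, we conclude that at $\mu$-a.e.\ point of $S_{ij}$,
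\[
\frac12A_*(Z,Z)+V_*\ge\sigma_{ij}|\nn_{ij}(Z)|\qquad\text{for all }Z .
\]

{\bf 3.} We show that the normal stress vanishes, by a blow-up argument of the kind used in \cite{AS}. Let $S_*:=S[A_*,V_*]$. At $\mu$-a.e.\ $p\in S_{ij}$, the rescalings of $\mu$ about $p$ converge to $\cH^n\res\Pi$, where $\Pi=\ker\nn_{ij}(p)$. By the Besicovitch differentiation theorem we may also assume that
\[
r^{-n}\,|T-S_*(p)\mu|(B_r(p))\to0\qquad\text{as }r\to0 .
\]
We test \eqref{conslim} with $r^{1-n}Y((\cdot-p)/r)$ and let $r\to0$. This gives
\[
\int_\Pi S_*^{\al\bt}(p)\,\partial_\al Y_\bt\,d\cH^n=0\qquad\text{for all }Y\in C^1_c(\R^{1+n}).
\]
Choosing $Y$ to be the linear function $\nn_{ij}(p)$ times an arbitrary test field, we find that $S_*^{\al\bt}(p)\,\nn_{ij}(p)_\al=0$.

Lemma \ref{algebra} now applies at $\mu$-a.e.\ point. It shows that the interfaces are timelike and that $S_*\mu-T_E$ satisfies the DEC. In particular $0\le T_E^{00}\le T^{00}$, so $T_E$ is a Radon measure. The remaining part of $T$ is $S[A^s,V^s]$, which also satisfies the DEC.
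\end{proof}

\section{Interface confinement functional}\label{S:conf}

Throughout this section and the next, $(\Omega_i)$ is a minimal network near $\overline\cC$ that satisfies (H). We set
\[
\rho_{ij}:=\min\{1,\dist(\cdot,\Gamma_{ij})\},
\]
where the distance is Euclidean, and $\rho_{ij}:=1$ if $\Gamma_{ij}$ is empty. Constants may depend on the network and on $\cC$.

The next proposition provides a timelike vector field $X$, which replaces the time direction of the normal coordinates in \cite{CJ}. It also provides functions $f_{ij}$, which replace the quadratic weight used there.

\begin{prop}\label{calib}
In a neighborhood of $\overline\cC$ there are a smooth future-directed timelike vector field $X$, whose flow preserves every $\Gamma_{ij}$, and $C^{1,1}$ vector fields $\xi_1,\dots,\xi_K$ with $\ip{\xi_i,X}=0$, such that the following holds. For $i\ne j$ let
\[
\nu_{ij}:=\frac{\xi_i-\xi_j}{\sigma_{ij}},\qquad f_{ij}:=1-\ip{\nu_{ij},\nu_{ij}} .
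\]
Then
\begin{equation}\label{c1}
\nu_{ij}=\bar N_{ij}\ \text{ on }\Gamma_{ij},\qquad f_{ij}\ge c\,\rho_{ij}^2,
\end{equation}
and
\begin{equation}\label{c2}
|Xf_{ij}|\le C\rho_{ij}^2,\qquad|\dv\nu_{ij}|+|\nu_{ij}^\flat\wedge\cL_X\nu_{ij}^\flat|\le C\rho_{ij}\qquad\text{in }\cC .
\end{equation}
\end{prop}

Given these fields, we put
\[
\omega_i^{\al\bt}:=X^\al\xi_i^\bt-\xi_i^\al X^\bt,
\]
and we define the \emph{confinement current} of a partition $E$ by
\begin{equation}\label{Kdef}
\cK^\al:=\sum_i\omega_i^{\al\bt}D_\bt\chi_i .
\end{equation}
Its flux through a time slice is our confinement functional. It gives full weight to a piece of $S_{ij}$ only if that piece lies on $\Gamma_{ij}$.

The heart of the construction is the following local statement. It is here that both equations of motion enter.

\begin{lem}\label{local}
Let $p$, $I$ and $(w_i)$ be as in \eqref{chart}, with $|I|\ge2$. Near $p$ there are smooth vector fields $(\hat\xi_i)_{i\in I}$ such that $\hat\nu_{ij}:=(\hat\xi_i-\hat\xi_j)/\sigma_{ij}$ satisfies
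\[
\hat\nu_{ij}=\bar N_{ij}\ \text{ on }\Gamma_{ij},\qquad\ip{\hat\nu_{ij},\hat\nu_{ij}}=1+O(\rho_{ij}^2),\qquad i\ne j\in I .
\]
\end{lem}

\begin{proof}
{\bf 1.} The vectors $\nabla(w_i-w_j)$ are spacelike near $p$, since at $p$ they are nonzero and orthogonal to a timelike vector. Set
\[
F_{ij}:=\sigma_{ij}\,\ip{\nabla(w_i-w_j),\nabla(w_i-w_j)}^{-1/2},
\]
so that $\sigma_{ij}\bar N_{ij}=F_{ij}\nabla(w_i-w_j)$ on $\Gamma_{ij}$. Up to a factor, the only linear relation among $\nabla(w_i-w_j)$, $\nabla(w_j-w_k)$ and $\nabla(w_k-w_i)$ is that their sum vanishes. Thus \eqref{young} implies that
\begin{equation}\label{Fmatch}
F_{ij}=F_{ik}\qquad\text{on }\Gamma_{ij}\cap\Gamma_{ik}.
\end{equation}

We claim that for every $i\in I$ there is a smooth function $\lambda_i$ such that $\lambda_i=F_{ij}$ on $\Gamma_{ij}$ for all $j\in I\setminus\{i\}$. Fix $i$, and number the other elements of $I$ as $1,\dots,d$. Complete $y_j:=w_i-w_j$ to a coordinate system. Then $\Gamma_{ij}$ is the face $\{y_j=0\}$ of the orthant $\{y_1,\dots,y_d\ge0\}$. Let $\pi_j$ be the map that sets $y_j$ to zero, and define
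\[
\lambda^{(0)}:=0,\qquad\lambda^{(j)}:=\lambda^{(j-1)}+(F_{ij}-\lambda^{(j-1)})\circ\pi_j .
\]
Clearly $\lambda^{(j)}=F_{ij}$ on $\Gamma_{ij}$. For $l<j$, the map $\pi_j$ sends $\Gamma_{il}$ into $\Gamma_{il}\cap\Gamma_{ij}$. On that set $F_{ij}=F_{il}=\lambda^{(j-1)}$, by \eqref{Fmatch} and induction. So $\lambda^{(j)}=F_{il}$ on $\Gamma_{il}$ as well, and $\lambda_i:=\lambda^{(d)}$ proves the claim.

{\bf 2.} Since the differentials $d(w_i-w_{i_0})$ are independent, there is a smooth vector field $Z$ with
\[
Z(w_i-w_j)=-\dv(\lambda_i\nabla w_i)+\dv(\lambda_j\nabla w_j)\qquad\text{for all }i,j\in I .
\]
Indeed, the equations with $j=i_0$ can be solved, and they imply the others. We define
\[
\hat\xi_i:=\lambda_i\nabla w_i+w_iZ .
\]
On $\Gamma_{ij}$ we have $w_i=w_j$ and $\lambda_i=\lambda_j=F_{ij}$. Hence $\hat\nu_{ij}=\bar N_{ij}$ there, and
\[
\sigma_{ij}\dv\hat\nu_{ij}=(w_i-w_j)\dv Z=0\qquad\text{on }\Gamma_{ij}.
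\]
For any $C^1$ extension $\nu$ of $\bar N_{ij}$, the tangential divergence of $\nu$ is the mean curvature of $\Gamma_{ij}$ up to sign, and so it vanishes. Therefore
\begin{equation}\label{divnu}
\dv\nu=\frac12\,\bar N_{ij}\ip{\nu,\nu}\qquad\text{on }\Gamma_{ij}.
\end{equation}
It follows that the normal derivative of $\ip{\hat\nu_{ij},\hat\nu_{ij}}$ vanishes on $\Gamma_{ij}$. So do its tangential derivatives, and Taylor's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{calib}]
{\bf 1.} We first construct $X$. Near a point $p$, complete the functions $w_i-w_{i_0}$ to a coordinate system in which one of the remaining coordinate vector fields is future-directed timelike. This field annihilates all the differences $w_i-w_j$. Patching such fields with a partition of unity, we obtain a smooth future-directed timelike $X$ with $\ip{X,\bar N_{ij}}=0$ on every $\Gamma_{ij}$.

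Near $p$, define for $i\in I$
\[
s_i:=\max_{l\in I}w_l-w_i,\qquad g_i:=\sum_{j\in I}(w_j-w_i)_+^2 .
\]
Then $g_i\in C^{1,1}$, its zero set is $\overline\Omega_i$, and
\begin{equation}\label{compare}
g_i\simeq s_i^2,\qquad\rho_{ij}\simeq s_i+s_j\qquad\text{for }i\ne j\in I,
\end{equation}
where $\simeq$ means comparability up to constants. For the second relation, note that $s_i+s_j$ is Lipschitz and vanishes on $\Gamma_{ij}$. Conversely, one reaches $\Gamma_{ij}$ by lowering every $w_l$ that exceeds $\min\{w_i,w_j\}$ to that value.

The function $X(w_j-w_i)$ vanishes on $\Gamma_{ij}$, so it is $O(s_i+s_j)$. Where $w_j\ge w_i$ we have $s_j\le s_i$. Consequently
\begin{equation}\label{Xg}
|Xg_i|\le Cg_i .
\end{equation}
By Gronwall's inequality the flow of $X$ preserves $\overline\Omega_i$ in both time directions. Hence it preserves $\Gamma_{ij}$.

{\bf 2.} Next we find fields $\xi_i$ satisfying \eqref{c1} near a given point $p$. If $|I|=1$, we take them all to be zero. Otherwise, let $\tilde\xi_i$ be the orthogonal projection onto $X^\perp$ of the field $\hat\xi_i$ from Lemma \ref{local}, and let $\tilde\nu_{ij}:=(\tilde\xi_i-\tilde\xi_j)/\sigma_{ij}$. Since $\ip{\hat\nu_{ij},X}=O(\rho_{ij})$, we still have
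\[
\tilde\nu_{ij}=\bar N_{ij}\ \text{ on }\Gamma_{ij},\qquad\ip{\tilde\nu_{ij},\tilde\nu_{ij}}=1+O(\rho_{ij}^2).
\]
The metric is positive definite on $X^\perp$. For fixed $i$, the vectors $\tilde\xi_i-\tilde\xi_j$, $j\in I\setminus\{i\}$, are linearly independent at $p$. So there are smooth fields $\zeta_i\in X^\perp$ near $p$ with
\[
\ip{\zeta_i,\tilde\xi_i-\tilde\xi_j}=1\qquad\text{for all }j\in I\setminus\{i\}.
\]
For $i\in I$ and a constant $\Lambda>0$, we define
\[
\xi_i:=\tilde\xi_i-\Lambda g_i\zeta_i .
\]
Since $g_i=g_j=0$ on $\Gamma_{ij}$, we have $\nu_{ij}=\bar N_{ij}$ there. By \eqref{compare},
\[
\sigma_{ij}^2\ip{\nu_{ij},\nu_{ij}}\le\sigma_{ij}^2+C\rho_{ij}^2-2\Lambda(g_i+g_j)+C\Lambda^2\rho_{ij}^4,\qquad g_i+g_j\ge c\rho_{ij}^2 .
\]
We fix $\Lambda$ large and then shrink the neighborhood. This gives \eqref{c1} for $i,j\in I$.

It remains to define $\xi_l$ for $l\notin I$. Let $x_1,\dots,x_K$ be the points from (H). After an orthogonal projection, we may assume that they lie in the affine hull of $\{x_i:i\in I\}$. The points $\xi_i(p)$, $i\in I$, have mutual distances $\sigma_{ij}$ in $X(p)^\perp$. So there is an affine isometry of this hull into $X(p)^\perp$ that takes $x_i$ to $\xi_i(p)$. Let $\xi_l(p)$ be the image of $x_l$, and extend it to a smooth section of $X^\perp$. If $k\ne l$ are not both in $I$, then $f_{kl}(p)>0$. Thus \eqref{c1} holds for these pairs too, in a smaller neighborhood.

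{\bf 3.} We cover $\overline\cC$ by finitely many such neighborhoods and combine the local fields with a smooth partition of unity. The identity in \eqref{c1} is preserved. So is the inequality, because $\nu\mapsto\ip{\nu,\nu}$ is convex on $X^\perp$. By \eqref{Xg}, the resulting fields have the form
\begin{equation}\label{split}
\xi_i=\xi_i'+\xi_i'',\qquad\xi_i'\text{ smooth},\qquad|\xi_i''|+|\nabla_X\xi_i''|\le C\rho_{ij}^2\ \text{ for all }j\ne i .
\end{equation}

{\bf 4.} Finally we deduce \eqref{c2}. We fix $i\ne j$ and drop these indices. The function $f\in C^{1,1}$ attains its minimum value $0$ on $\Gamma$. So $df=0$ on $\Gamma$ and $f=O(\rho^2)$. By \eqref{divnu}, $\dv\nu=0$ on $\Gamma$.

If $Y$ is a vector field tangent to $\Gamma$, then so is $[X,Y]$. Hence on $\Gamma$,
\[
(\cL_X\nu^\flat)(Y)=X\ip{\nu,Y}-\ip{\nu,[X,Y]}=0 .
\]
Thus $\dv\nu$ and $\nu^\flat\wedge\cL_X\nu^\flat$ are Lipschitz and vanish on $\Gamma$, which proves the second estimate in \eqref{c2}.

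By \eqref{split} we can write $f=f'+f''$, with $f'$ smooth and $|f''|+|Xf''|\le C\rho^2$. Then $f'=O(\rho^2)$, so $df'=0$ on $\Gamma$. Since $X$ is tangent to $\Gamma$, both $Xf'$ and $d(Xf')=\cL_Xdf'$ vanish on $\Gamma$. Therefore $Xf'=O(\rho^2)$, and the proof is complete.
\end{proof}

\section{Weighted energy estimate}\label{S:energy}

Let $(E,T)$ be a generalized flow with data $(\chi^0,\pp)$. We subtract the confinement current \eqref{Kdef} from the energy current associated to $X$, and define
\[
\cP^\al:=-T^{\al\bt}X_\bt-\cK^\al .
\]
The initial value of $\cP^0$ is the measure on $\cC_0$ given by
\[
h:=-X_\bt\pp^\bt-\sum_i\omega_i^{0\bt}D_\bt\chi_i^0 .
\]
Only spatial derivatives of $\chi_i^0$ appear here, as $\omega_i^{00}=0$. We write $h^+$ for the positive part of $h$.

\begin{prop}\label{stab}
There is a constant $C$, independent of the generalized flow, such that
\begin{equation}\label{stabest}
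T'^{\,00}(\cC)+\sum_{i<j}\int_{S_{ij}}\big(|N_{ij}-\nu_{ij}|^2+\rho_{ij}^2\big)\,dA\ \le\ C\,h^+(\cC_0).
\end{equation}
If $\chi_i^0=1_{\Omega_i}(0,\cdot)$ and $\pp=\bar\pp(0)$, then $E_i=\Omega_i\cap\cC$ up to null sets, and $T=\bar T$ in $\cC$.
\end{prop}

The proof rests on a pointwise computation. It shows that the contribution of a wall to $\cP$ has the form of the energy current of a scalar field with gradient $N-\nu$ and potential $f/2$.

\begin{lem}\label{pointwise}
Fix $i\ne j$ and a point of $\cC$, and write $\nu=\nu_{ij}$ and $f=f_{ij}$. For a vector $N$ with $\ip{N,N}=1$, let $\delta:=N-\nu$ and
\begin{align*}
P&:=X-\ip{X,N}N-\big(\ip{\nu,N}X-\ip{X,N}\nu\big),\\
Q&:=\dv X-\ip{\nabla_NX,N}-\ip{(\dv X)\nu+\nabla_X\nu-(\dv\nu)X-\nabla_\nu X,\ N}.
\end{align*}
Then $P$ is future-directed causal or zero, and
\[
P^0\ge c\,(|\delta|^2+f),\qquad|Q|\le C\,(|\delta|^2+f),
\]
with constants independent of the point and of $N$.
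\end{lem}

\begin{proof}
From $\ip{N,N}=1$ and $\ip{\nu,X}=0$ we get
\begin{equation}\label{ids}
2\ip{\nu,\delta}=f-\ip{\delta,\delta},\qquad1-\ip{\nu,N}=\frac12\big(\ip{\delta,\delta}+f\big),\qquad\ip{X,N}=\ip{X,\delta}.
\end{equation}
Hence
\[
P=\frac12\big(\ip{\delta,\delta}+f\big)X-\ip{X,\delta}\delta .
\]
That is, $P^\al=-S^{\al\bt}X_\bt$ for $S=S[\delta^\flat\otimes\delta^\flat,f/2]$. So $P$ is future-directed causal or zero. Since $X-c\,\partial_t$ is future-directed for small $c$,
\[
P^0=S(\partial_t,X)\ge cS_{00}=\frac c2(|\delta|^2+f).
\]

Next, regrouping the terms of $Q$ gives
\[
Q=(1-\ip{\nu,N})\dv X-\ip{\nabla_\delta X,N}-\ip{\nabla_X\nu,N}+\ip{X,\delta}\dv\nu .
\]
We insert $N=\nu+\delta$, and use $\ip{\nabla_X\nu,\nu}=-\frac12Xf$ and $(\cL_X\nu^\flat)(\delta)=\ip{\nabla_X\nu,\delta}+\ip{\nabla_\delta X,\nu}$. The result is
\begin{equation}\label{Qformula}
Q=\frac12\big(\ip{\delta,\delta}+f\big)\dv X-\ip{\nabla_\delta X,\delta}+\frac12Xf+\ip{X,\delta}\dv\nu-(\cL_X\nu^\flat)(\delta).
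\end{equation}
By \eqref{c1} and \eqref{c2}, the first four terms are $O(|\delta|^2+f)$. So is the last one at points where $f\ge\frac12$.

Where $f<\frac12$ we have $|\nu|^2\ge\frac12$. Then \eqref{c2} implies that $\cL_X\nu^\flat=\lambda\nu^\flat+O(\sqrt f)$ for some bounded $\lambda$. By \eqref{ids},
\[
|(\cL_X\nu^\flat)(\delta)|\le C|\ip{\nu,\delta}|+C\sqrt f\,|\delta|\le C(|\delta|^2+f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{stab}]
{\bf 1.} We compute the divergence of $\cP$. Let $\phi\in C_c^\infty(\cC)$. Since $\omega_i$ is antisymmetric and $C^{1,1}$, the vector field $Y^\bt:=\partial_\al(\phi\,\omega_i^{\al\bt})$ is Lipschitz and divergence-free. The Gauss--Green formula for $BV$ functions gives
\[
\int_{t>0}\partial_\al(\phi\,\omega_i^{\al\bt})\,dD_\bt\chi_i=-\int_{\cC_0}Y^0\chi_i^0\,dx=-\int_{\cC_0}\phi\,\omega_i^{0\bt}\,dD_\bt\chi_i^0 .
\]
We sum over $i$ and subtract the result from \eqref{conslim}, tested with $-\phi X$. This yields
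\begin{equation}\label{balance}
\int\partial_\al\phi\,d\cP^\al+\int\phi\,d\cQ+\int_{\cC_0}\phi\,dh=0,
\end{equation}
where
\[
\cQ:=-\partial_\al X_\bt\,T^{\al\bt}-\sum_i\partial_\al\omega_i^{\al\bt}\,D_\bt\chi_i .
\]

{\bf 2.} On $S_{ij}$ we have $D\chi_i=-D\chi_j=N_{ij}^\flat\,dA$. Also,
\[
\partial_\al\omega_i^{\al\bt}=\big((\dv X)\xi_i+\nabla_X\xi_i-(\dv\xi_i)X-\nabla_{\xi_i}X\big)^\bt .
\]
Let $P_{ij}$ and $Q_{ij}$ be the quantities of Lemma \ref{pointwise} with $N=N_{ij}$. Since $T=T'+T_E$, we obtain
\begin{align*}
\cP^\al&=-T'^{\,\al\bt}X_\bt+\sum_{i<j}\sigma_{ij}P_{ij}^\al\,dA\res S_{ij},\\
\cQ&=-\partial_\al X_\bt\,T'^{\,\al\bt}+\sum_{i<j}\sigma_{ij}Q_{ij}\,dA\res S_{ij}.
\end{align*}
Now $T'$ satisfies the DEC. Together with Lemma \ref{pointwise}, this shows that $\cP$ is future-directed causal and that
\begin{equation}\label{coercive}
\cP^0\ge c\,T'^{\,00}+c\sum_{i<j}\big(|N_{ij}-\nu_{ij}|^2+f_{ij}\big)\,dA\res S_{ij},\qquad|\cQ|\le C_1\cP^0 .
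\end{equation}

{\bf 3.} We conclude as in the conservation theorem of \cite[Section 4.3]{HE}. Take $\phi=e^{-(C_1+1)t}\vartheta$ in \eqref{balance}, where $\vartheta$ is a causal cutoff. Since $\cP$ is future-directed causal, the measure $\partial_\al\vartheta\,\cP^\al$ is nonpositive. Hence
\[
\int e^{-(C_1+1)t}\vartheta\,d\cP^0\le\int_{\cC_0}\vartheta\,dh\le h^+(\cC_0).
\]
Exhausting $\cC$ by compact sets on which $\vartheta=1$, and using \eqref{coercive} and \eqref{c1}, we arrive at \eqref{stabest}.

{\bf 4.} Suppose now that the data are those of the network. On $\Gamma_{ij}(0)$ we have $\nu_{ij}=\bar N_{ij}$ and $\ip{X,\bar N_{ij}}=0$. It follows that
\[
-X_\bt\bar\pp^\bt(0)=\sum_{i<j}\sigma_{ij}X^0\gamma^{-1}\,\cH^{n-1}\res\Gamma_{ij}(0)=\sum_i\omega_i^{0\bt}D_\bt\chi_i^0 .
\]
So $h=0$. Then \eqref{stabest} implies that $T'=0$ and that $S_{ij}\subset\Gamma_{ij}$ up to an $\cH^n$-null set. Thus each $\chi_i$ is locally constant in the complement of $\bigcup\Gamma_{kl}$.

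Take a point of $\cC$ in this complement, and follow the flow of $X$ backward from it. The trajectory stays in $\cC$, because $X$ is timelike. It avoids $\bigcup\Gamma_{kl}$, by Proposition \ref{calib}, and it reaches $t=0$. Near its endpoint $\chi_i=1_{\Omega_i}$, since the traces agree, and so the same holds all along it. Therefore $E_i=\Omega_i\cap\cC$ up to a null set, and $T=T_E=\bar T$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf 1.} By \eqref{prepared}, the initial energies are locally bounded along every sequence $\e\to0$. Proposition \ref{limit} gives a subsequence converging to a generalized flow, whose data are those of the network. By Proposition \ref{stab}, this flow is $((\Omega_i),\bar T)$. The limit does not depend on the subsequence, so $T_\e\wto\bar T$. Both $\chi_i(t)$ and $1_{\Omega_i}(t,\cdot)$ are continuous in $L^1_{loc}$, so they agree for every $t$. This proves the first assertion in \eqref{conclusion}.

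Let $\phi\in C_c^\infty(\cC_t)$. By \eqref{cons} and the energy bound, the functions
\[
s\mapsto\int\phi\,T_\e^{0\al}(s)\,dx
\]
are uniformly Lipschitz on $[0,t]$, and in fact on a slightly larger interval. They converge in the sense of distributions to the continuous function $s\mapsto\int\phi\,d\bar\pp^\al(s)$. Hence they converge uniformly. Together with the energy bound, this proves the second assertion in \eqref{conclusion}.

{\bf 2.} It remains to construct initial data. We first choose approximate wall profiles. Fix $\kappa\in(0,1)$. For $i<j$, take a polygonal path from $a_j$ to $a_i$ that nearly attains $\sigma_{ij}$, and traverse it with speed $\sqrt{2W+s}$ for a small $s>0$. This gives a Lipschitz map $q=q_{ij}:\R\to\R^m$ and a number $L$ such that
\[
q=a_j\text{ on }(-\infty,-L],\qquad q=a_i\text{ on }[L,\infty),
\]
\[
\sigma_{ij}\le\bt_{ij}:=\int_\R\frac12|q'|^2+W(q)\le\sigma_{ij}+\kappa .
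\]
Since $\int|q'|\sqrt{2W(q)}\ge\sigma_{ij}$, we have $\int\big(|q'|-\sqrt{2W(q)}\big)^2\le2\kappa$. It follows that
\[
\al_{ij}:=\int_\R|q'|^2=\sigma_{ij}+O(\sqrt\kappa).
\]

{\bf 3.} By patching the local functions $\sigma_{ij}^{-1}F_{ij}\,(w_i-w_j)$, we obtain a smooth function $d_{ij}$ near $\Gamma_{ij}$ with $d_{ij}=0$ and $\nabla d_{ij}=\bar N_{ij}$ on $\Gamma_{ij}$. Let $J$ be the union of the junctions $\Gamma_{ij}\cap\Gamma_{ik}$, $j\ne k$. We work at $t=0$, on a ball slightly larger than $\cC_0$.

By \eqref{compare}, there are constants $M_1$ and $M_2$, depending on $L$, such that the following holds for small $\e$ on the set $\{\dist(\cdot,J)\ge M_2\e\}$. The layers $\{\rho_{ij}\le M_1\e\}$ are disjoint. On the boundary of such a layer, $d_{ij}>L\e$ in $\Omega_i$ and $d_{ij}<-L\e$ in $\Omega_j$. On this set we define
\[
(U^0,U^1):=\Big(q_{ij}\big(\tfrac{d_{ij}}\e\big),\ \tfrac1\e\,q_{ij}'\big(\tfrac{d_{ij}}\e\big)\,\partial_td_{ij}\Big)\quad\text{in the layer around }\Gamma_{ij},
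\]
and $(U^0,U^1):=(a_l,0)$ in the rest of $\Omega_l$.

Let $\theta_\e:\R^n\to[0,1]$ be a Lipschitz function with $|\nabla_x\theta_\e|\le C/\e$ that vanishes where $\dist(\cdot,J)\le M_2\e$ and equals $1$ where $\dist(\cdot,J)\ge2M_2\e$. We take
\[
(u_\e,\partial_tu_\e)|_{t=0}:=\theta_\e\,(U^0,U^1),
\]
multiplied by a fixed cutoff function equal to $1$ on $\cC_0$.

The set where $\theta_\e\ne1$ has measure $O(\e^2)$, and the energy density on it is $O(1/\e)$. Its contribution therefore tends to zero. Clearly $u_\e(0)\to\bar u(0)$ in $L^1(\cC_0)$. In the rest of the layer around $\Gamma_{ij}$,
\[
T_\e^{\al\bt}=\frac1\e\Big[|q_{ij}'|^2\,\partial^\al d_{ij}\,\partial^\bt d_{ij}-\eta^{\al\bt}\Big(\frac12|q_{ij}'|^2\ip{\nabla d_{ij},\nabla d_{ij}}+W(q_{ij})\Big)\Big],
\]
with $q_{ij}$ evaluated at $d_{ij}/\e$. Since $|\nabla_xd_{ij}|=\gamma$ on $\Gamma_{ij}$, the coarea formula gives
\[
T_\e^{0\mu}(0)\wto\sum_{i<j}\big(\al_{ij}\bar N_{ij}^0\bar N_{ij}^\mu-\bt_{ij}\,\eta^{0\mu}\big)\gamma^{-1}\,\cH^{n-1}\res\Gamma_{ij}(0).
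\]
The right-hand side differs from $\bar\pp^\mu(0)$ by $O(\sqrt\kappa)$ in total variation. Letting $\kappa\to0$ sufficiently slowly as $\e\to0$, we obtain data that satisfy \eqref{prepared}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} N.~D. Alikakos and Z. Geng, \emph{On the triple junction problem without symmetry hypotheses}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AS} L. Ambrosio and H.~M. Soner, \emph{A measure-theoretic approach to higher codimension mean curvature flows}, Ann. Scuola Norm. Sup. Pisa 25 (1997).

\bibitem{AMMMO} P.~P. Avelino, C.~J.~A.~P. Martins, J. Menezes, R. Menezes and J.~C.~R.~E. Oliveira, \emph{Dynamics of domain wall networks with junctions}, Phys. Rev. D 78 (2008).

\bibitem{Baldo} S. Baldo, \emph{Minimal interface criterion for phase transitions in mixtures of Cahn--Hilliard fluids}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).

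\bibitem{BNO1} G. Bellettini, M. Novaga and G. Orlandi, \emph{Time-like minimal submanifolds as singular limits of nonlinear wave equations}, Phys. D 239 (2010).

\bibitem{BNO2} G. Bellettini, M. Novaga and G. Orlandi, \emph{Lorentzian varifolds and applications to relativistic strings}, Indiana Univ. Math. J. 61 (2012).

\bibitem{BGS} L. Bronsard, C. Gui and M. Schatzman, \emph{A three-layered minimizer in $\R^2$ for a variational problem with a symmetric three-well potential}, Comm. Pure Appl. Math. 49 (1996).

\bibitem{BR} L. Bronsard and F. Reitich, \emph{On three-phase boundary motion and the singular limit of a vector-valued Ginzburg--Landau equation}, Arch. Ration. Mech. Anal. 124 (1993).

\bibitem{CHT} S.~M. Carroll, S. Hellerman and M. Trodden, \emph{Domain wall junctions are 1/4-BPS states}, Phys. Rev. D 61 (2000).

\bibitem{CKS} E.~J. Copeland, T.~W.~B. Kibble and D.~A. Steer, \emph{Collisions of strings with Y junctions}, Phys. Rev. Lett. 97 (2006).

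\bibitem{CJ} M. Czubak and R.~L. Jerrard, \emph{Topological defects in the abelian Higgs model}, Discrete Contin. Dyn. Syst. 35 (2015).

\bibitem{dPJM} M. del Pino, R.~L. Jerrard and M. Musso, \emph{Interface dynamics in semilinear wave equations}, Comm. Math. Phys. 373 (2020).

\bibitem{EJ} M. El Smaily and R.~L. Jerrard, \emph{A refined description of evolving interfaces in certain nonlinear wave equations}, NoDEA Nonlinear Differential Equations Appl. 25 (2018).

\bibitem{FHLS} J. Fischer, S. Hensel, T. Laux and T.~M. Simon, \emph{The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions}, arXiv:2003.05478.

\bibitem{FM} J. Fischer and A. Marveggio, \emph{Quantitative convergence of the vectorial Allen--Cahn equation towards multiphase mean curvature flow}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 41 (2024).

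\bibitem{GT} G.~W. Gibbons and P.~K. Townsend, \emph{Bogomol'nyi equation for intersecting domain walls}, Phys. Rev. Lett. 83 (1999).

\bibitem{HE} S.~W. Hawking and G.~F.~R. Ellis, \emph{The large scale structure of space-time}, Cambridge University Press, 1973.

\bibitem{HL} S. Hensel and T. Laux, \emph{Weak-strong uniqueness for the mean curvature flow of double bubbles}, Interfaces Free Bound. 25 (2023).

\bibitem{J} R.~L. Jerrard, \emph{Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space}, Anal. PDE 4 (2011).

\bibitem{JS} R.~L. Jerrard and D. Smets, \emph{On the motion of a curve by its binormal curvature}, J. Eur. Math. Soc. 17 (2015).

\bibitem{LS} T. Laux and T.~M. Simon, \emph{Convergence of the Allen--Cahn equation to multiphase mean curvature flow}, Comm. Pure Appl. Math. 71 (2018).

\bibitem{LM} G. Lawlor and F. Morgan, \emph{Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms}, Pacific J. Math. 166 (1994).

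\bibitem{Neu} J.~C. Neu, \emph{Kinks and the minimal surface equation in Minkowski space}, Phys. D 43 (1990).

\bibitem{SS} \'E. Sandier and P. Sternberg, \emph{Allen--Cahn solutions with triple junction structure at infinity}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{ShS} J. Shatah and M. Struwe, \emph{Geometric wave equations}, Courant Lecture Notes in Mathematics 2, 1998.

\end{thebibliography}

\end{document}
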